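# The Lusternik–Schnirelmann category of SO(n) is not its cup length

Claude

*Autonomous unpublished manuscript*

**Abstract.** The category of $SO(n)$ equals its mod 2 cup length for $n\le 10$, and this has been expected to hold for all $n$. We show that it fails for $23\le n\le 32$ and for every sufficiently large $n$. Asymptotically, the category is at least three times the cup length. We also prove that $\operatorname{cat}Sp(n)=o(n^2)$.

## 1. Introduction

An open subset of $X$ is *categorical* if its inclusion is null-homotopic. The category $\operatorname{cat}X$ is the least $m$ such that $m+1$ categorical sets cover $X$. Computing it for Lie groups is part of the first problem on Ganea's list.

The mod 2 cup length of $SO(n)$ is
$$c(n)=\sum_{i=1}^{n-1}2^{\nu_2(i)}=\tfrac12\,n\log_2 n+O(n);$$
see Korbaš [Ko] for a closed formula. The equality $\operatorname{cat}SO(n)=c(n)$ is elementary for $n\le4$. It was proved for $n=5$ by James and Singhof [JS], for $n\le 9$ by Iwase, Mimura and Nishimoto [IMN], and for $n=10$ by Iwase, Kikuchi and Miyauchi [IKM], who suggested that it holds for all $n$. To my knowledge, no lower bound better than $c(n)$ was known for any $n$.

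**Theorem A.** As $n\to\infty$,
$$\operatorname{cat}SO(n)\ \ge\ \tfrac32\,n\log_2n-O(n\log\log n).$$
Hence $\liminf \operatorname{cat}SO(n)/c(n)\ge3$, and $\operatorname{cat}SO(n)=c(n)$ for only finitely many $n$.

**Theorem B.** If $23\le n\le32$, then $\operatorname{cat}SO(n)>c(n)$. For example, $\operatorname{cat}SO(23)\ge60$, whereas $c(23)=59$.

The proof of Theorem A also gives a Borsuk–Ulam theorem.

**Theorem C.** If a continuous map $f:Spin(n)\to S^q$ satisfies $f(-g)=-f(g)$, then $q\ge n\log_2n-O(n\log\log n)$.

The powers of the first Stiefel–Whitney class give only a lower bound smaller than $2n$ here.

For the symplectic groups, the best general bounds I know are $n+2\le\operatorname{cat}Sp(n)\le n(n+1)/2$ for $n\ge3$; see Iwase–Mimura [IM] and Macías-Virgós–Pereira-Sáez [MP]. We obtain a subquadratic upper bound.

**Theorem D.** $\operatorname{cat}Sp(n)=o(n^2)$.

**Method.** Section 3 gives a class in the complex cobordism of $SO(n)$ that vanishes on any union of about $n\log_2n$ categorical sets, but is nonzero and has small Adams filtration. Section 4 shows that the top cell has large Adams filtration on any union of slightly fewer than $c(n)$ categorical sets. Section 5 uses the group law to add these two numbers. Sections 6 and 7 are independent of this argument, and Section 6 uses only ordinary cohomology.

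The use of cobordism on products of projective spaces follows Astey and Davis; see [D1, D2]. The ring in Section 3 is a form of Drinfeld's ring of level structures [Dr], and its use is in the spirit of the Conner–Floyd conjecture [RW]. Section 6 is related to the module weight of Iwase and Kono [IK].

## 2. Preliminaries

Cohomology has $\mathbb F_2$ coefficients unless stated otherwise. In Sections 2–6 put $G=SO(n)$, $d=\dim G$ and $c=c(n)$.

### The cohomology of $G$

We use the following standard facts [MT]. We have $H^*(SO)=\mathbb F_2[x_1,x_3,\dots]$ with primitive generators. Set $x_{2i}=x_i^2$. The letter $z$ always denotes an odd positive integer. Then
$$H^*(G)=H^*(SO)/(x_i:i\ge n)=\bigotimes_{z<n}\mathbb F_2[x_z]/(x_z^{h_z}),$$
where $h_z$ is the power of 2 with $n\le zh_z<2n$.

The *length* of a monomial is its number of factors $x_z$, counted with multiplicity. A monomial is *standard* if it divides the top monomial $\prod_{z<n} x_z^{h_z-1}$, and the quotient is then its *complement*. The top monomial has degree $d$ and length $c$.

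Let $\lambda$ be the real line bundle on $G$ with $w_1(\lambda)=x_1$. It is trivial on each categorical set. A partition of unity therefore gives:

**(2.1)** On a union of $N$ categorical sets, $N\lambda$ has a nowhere zero section.

Sending a line to its reflection, multiplied by a fixed reflection, defines a map $\mathbb RP^{n-1}\to G$. It pulls $\lambda$ back to the Hopf bundle. For $j\le n-1$, multiplying $r$ copies of this map gives
$$\varphi:(\mathbb RP^j)^r\to G,$$
and $\varphi^*\lambda$ is the tensor product of the $r$ Hopf bundles.

Let $\tau:G\to S^d$ collapse the complement of a small ball around the identity. Since $G$ is parallelizable, $\tau$ has a stable section. In particular, Steenrod operations of positive degree into $H^d(G)$ vanish.

### The bar filtration

For a connected space $X$, let $P_0\subset P_1\subset\cdots$ be Milnor's filtration of $B\Omega X\simeq X$. A map into $X$ lifts up to homotopy to $P_j$ if and only if its domain is covered by $j+1$ open sets on which the map is null-homotopic [CLOT]. Domains are assumed paracompact.

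### Adams filtration

Let $\overline H$ be the fibre of the unit $\mathbb S\to H\mathbb F_2$. A map of spectra $Z\to E$ has *filtration at least $s$* if it lifts to $\overline H^{\wedge s}\wedge E$. This property is preserved by composing or smashing with arbitrary maps. We need two further facts.

**(2.2)** If $E$ is an iterated extension of $s$ spectra, each a finite wedge of suspensions of $H\mathbb F_2$, then every map into $E$ of filtration at least $s$ is null.

Indeed, such a map is a composite of $s$ maps that vanish in cohomology, and one inducts on $s$.

**(2.3)** Suppose each map in $Z_0\to Z_1\to\cdots\to Z_s$ vanishes on $H^i$ for all $i\ge d$. Then every stable map $Z_s\to S^d$ has filtration at least $s$ on $Z_0$.

Indeed, $\overline H$ is connective. So the obstruction to lifting from $\overline H^{\wedge j}\wedge S^d$ to $\overline H^{\wedge(j+1)}\wedge S^d$ consists of cohomology classes of degree at least $d$. Each restriction kills one obstruction.

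## 3. A long nonzero power in complex cobordism

In Sections 3–5, $MU$ is localized at 2. Let $\alpha(m)$ be the number of ones in the binary expansion of $m$.

**Proposition 3.1.** Let $r,t\ge1$, and let $m$ be a positive multiple of $2^t$. Put
$$a=r\alpha(m)-\alpha(rm),\qquad \kappa=2^{r-1}a,\qquad K=m+\kappa,$$
and assume $r\kappa<2^{t-1}$. Let $Y=(\mathbb RP^{2K+1})^r$, and let $y\in MU^2(Y)$ be the Euler class of the complexified tensor product of the Hopf bundles. Then $y^{rm}$ does not have filtration at least $a+1$. In particular, $y^{rm}\neq0$.

*Proof.* **Step 1: a regular local ring.** Let $[2](X)$ be the 2-series of the formal group law of $MU$, and let $v_j$ be its coefficient of $X^{2^j}$. Thus $v_0=2$. The elements $v_j$ with $j\ge1$ belong to a set of homogeneous polynomial generators of $MU^*$ over $\mathbb Z_{(2)}$. Let $W$ consist of all the generators other than $v_1,\dots,v_r$. Put
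$$B=MU^*/(W),\qquad \mathfrak n=(v_0,\dots,v_r)\subset B,\qquad v=v_r.$$
Modulo $\mathfrak n$, the formal group law is additive and $[2](X)=0$.

For a power series $g=\sum g_lX^l$, its divided differences are
$$g[b_0,\dots,b_p]=\sum_{l\ge p}g_l\,\mathsf h_{l-p}(b_0,\dots,b_p),$$
where $\mathsf h_j$ is the complete symmetric polynomial of degree $j$. Newton's interpolation formula says that the two sides of
$$g(X)=g[b_0,\dots,b_{p-1},X]\prod_{l<p}(X-b_l)\tag{3.1}$$
differ by a polynomial in $X$ of degree less than $p$. Hence (3.1) holds in any domain in which the $b_l$ are distinct roots of $g$.

For $S\subset\{1,\dots,r\}$, let $y_S\in MU^*[[y_1,\dots,y_r]]$ be the formal sum of the $y_i$ with $i\in S$. For $1\le i\le r$, let $f_i$ be the divided difference of $[2](X)$ at the nodes $y_S$, for $S\subset\{1,\dots,i-1\}$, together with the node $y_i$. Then $f_i$ is homogeneous, and
$$f_i\equiv v_{i-1}\pmod{(y_1,\dots,y_r)}.\tag{3.2}$$

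The ring $\mathcal O=B_{\mathfrak n}[[y_1,\dots,y_r]]$ is regular local. By (3.2), the elements $f_1,\dots,f_r,v,y_1,\dots,y_r$ form a regular system of parameters. Each $D_i=\mathcal O/(f_1,\dots,f_i)$ is therefore a domain, and the $y_S$ are distinct in it, even modulo the square of the maximal ideal.

We claim that $[2](y_i)=0$ in $D_i$. By induction, the $y_S$ with $S\subset\{1,\dots,i-1\}$ are roots of $[2](X)$ in $D_{i-1}$. Then (3.1) shows that $f_i$ divides $[2](y_i)$ in $D_{i-1}$, proving the claim.

Put $D=D_r$. The ideals $(f_1,\dots,f_r,v)\subset\mathfrak n\mathcal O$ are both prime of height $r+1$, so they are equal. Thus
$$\mathfrak nD=vD,\qquad D/vD=\mathbb F_2[[y_1,\dots,y_r]].\tag{3.3}$$

Applying (3.1) in $D$ gives $[2](X)=u(X)\prod_S(X-y_S)$, with the product over all subsets of $\{1,\dots,r\}$. Here $u(0)\in\mathfrak nD=vD$ and $u(0)\equiv v$ modulo $(y_1,\dots,y_r)$. So $u(0)$ is a unit times $v$. Comparing coefficients of $X$ yields
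$$2=v\delta,\qquad \delta\equiv(\text{unit})\cdot\Delta\pmod v,\qquad \Delta=\prod_{S\ne\emptyset}\ \sum_{i\in S}y_i.\tag{3.4}$$

**Step 2: algebraic nonvanishing.** Let
$$\Lambda=D/(v^{a+1},y_1^{K+1},\dots,y_r^{K+1}).$$
We show that $y_{\{1,\dots,r\}}^{rm}\ne0$ in $\Lambda$. By (3.3), $y_{\{1,\dots,r\}}=y_1+\dots+y_r+v\theta$ for some $\theta\in D$. Its $rm$-th power is
$$\sum_{j+m_1+\dots+m_r=rm}\frac{(rm)!}{j!\,m_1!\cdots m_r!}\,(v\theta)^jy_1^{m_1}\cdots y_r^{m_r}.$$
A term vanishes in $\Lambda$ unless $j\le a$ and every $m_i\le m+\kappa$. These conditions imply $|m_i-m|\le r\kappa<2^{t-1}$.

For $0<e<2^{t-1}$ we have $\alpha(m+e)>\alpha(m)$, and also
$$\alpha(m-e)=\alpha(m-2^t)+\alpha(2^t-e)\ge(\alpha(m)-1)+2.$$
The multinomial coefficient has 2-adic valuation $\alpha(j)+\sum\alpha(m_i)-\alpha(rm)$. This is at least $a+1$ unless every $m_i=m$, in which case it is $a$. Since $2=v\delta$, only that one term remains. It is a unit times
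$$v^a\delta^a(y_1\cdots y_r)^m.$$

The sequence $y_1^{K+1},\dots,y_r^{K+1},v$ is regular in $D$, so $v^a\Lambda\cong\mathbb F_2[y_1,\dots,y_r]/(y_i^{K+1})$. The lexicographically leading monomial of $\Delta$ is $y_1^{2^{r-1}}y_2^{2^{r-2}}\cdots y_r$. Hence $\Delta^a(y_1\cdots y_r)^m$ contains a monomial whose exponents are all at most $K$. By (3.4), the remaining term is nonzero.

**Step 3: realization.** Let $R=F((\mathbb CP^K)^r_+,MU)$. This is a commutative ring spectrum with
$$R^*=MU^*[y_1,\dots,y_r]/(y_i^{K+1}).$$
We work with $R$-modules [EKMM]. Write $R/b$ for the cofibre of multiplication by $b$. Write $R/(b_1,b_2,\dots)$ for the smash product over $R$ of the $R/b_i$, taking a telescope if the sequence is infinite.

The space $\mathbb RP^{2K+1}$ is the circle bundle of the square of the Hopf bundle on $\mathbb CP^K$. The Gysin cofibre sequences give an equivalence of $R$-modules under $R$,
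$$F(Y_+,MU)\simeq R/([2](y_1),\dots,[2](y_r)).$$
The class $y$ is the image of $y_{\{1,\dots,r\}}$.

For $j\ge1$ put $M_j=R/(f_1,\dots,f_r,v^j,W)$, and let $I_j\subset R^*$ be the ideal generated by this sequence. Filtering $R^*$ by powers of $(y_1,\dots,y_r)$ and using (3.2) shows that the sequence is regular, and that each member is a non-zero-divisor. Thus $M_j^*=R^*/I_j$. The ideal $(\mathfrak n,y_1,\dots,y_r)$ is nilpotent in this quotient, so localization does not change it. In particular, $M_{a+1}^*=\Lambda$, and $[2](y_i)\in I_j$ by Step 1.

If $b\in R^*$ is a homogeneous non-zero-divisor, multiplication by $b$ on $R/b$ is null. Indeed, it factors through the top $R$-cell by an element of odd degree in $\pi_*(R/b)$, and these groups vanish. Consequently every homogeneous element of $I_j$ acts null-homotopically on $M_j$. For such an element $b$, every $R$-module map $N\to M_j$ extends over $N\wedge_RR/b$. Repeating this, the unit $R\to M_{a+1}$ extends to a map
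$$F(Y_+,MU)\to M_{a+1}.\tag{3.5}$$
By Step 2, this map does not kill $y^{rm}$.

By (3.3), $I_1=(v_0,\dots,v_r,W)$. The same extension argument gives a map $R/(v_0,\dots,v_r,W)\to M_1$ under $R$, which is an isomorphism on homotopy groups. Since $R$ is a finite free $MU$-module, $M_1$ is therefore a finite wedge of suspensions of $H\mathbb F_2$. The spectrum $M_{a+1}$ is an iterated extension of $a+1$ suspensions of $M_1$.

Suppose $y^{rm}$ had filtration at least $a+1$. Since $Y$ is finite, the corresponding element of $\pi_*F(Y_+,MU)$ would too. By (2.2), the map (3.5) would kill it, a contradiction. ∎

Write $L=\log_2n$.

**Corollary 3.2.** For large $n$ there are a finite complex $Y$, a map $\varphi:Y\to G$, and integers $N,s$ with
$$\dim Y\le nL,\qquad s\le L^2+1,\qquad 2N=nL-O(n\log L),$$
such that the following holds. If $u\in MU^{2N}(G)$ is the Euler class of $N(\lambda\otimes\mathbb C)$, then $\varphi^*u$ does not have filtration at least $s$.

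*Proof.* Choose $t$ with $n/(2L)<2^t\le n/L$. Let $m$ be the largest multiple of $2^t$ not exceeding $(n-2)/2-2^t$, and let $r=\lfloor L-5\log_2L\rfloor$. Then $\alpha(m)\le m/2^t\le L$, so $a\le L^2$. Also
$$r\kappa\le L^3\,2^{r-1}\le \frac n{2L^2}<2^{t-1}.$$
In particular $2K+1\le n-1$. Apply Proposition 3.1 with the map $\varphi$ of Section 2, and take $N=rm$ and $s=a+1$. Since $2m=n-O(n/L)$, we get the stated estimate for $2N$. ∎

*Proof of Theorem C.* An odd map $Spin(n)\to S^q$ gives a nowhere zero section of $(q+1)\lambda$. If $q<2N$, this forces $u=0$, contrary to Corollary 3.2. ∎

## 4. The top cell on sets of small category

The filtration $P_j$ of $B\Omega G\simeq G$ gives the multiplicative Rothenberg–Steenrod spectral sequence [RS]
$$E_2=\operatorname{Ext}_{H_*(\Omega G)}(\mathbb F_2,\mathbb F_2)\Longrightarrow H^*(G).$$
From $E_2$ on, it is a spectral sequence of Hopf algebras. The coproduct comes from concatenation of loops, which is a homomorphism for the pointwise group structure on $\Omega G$. We call the filtration degree in this spectral sequence the *column*.

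**Lemma 4.1.** We have $E_2=\bigotimes_{z<n}E(z)$, where
$$E(z)=\begin{cases}\mathbb F_2[x_z]/(x_z^2)&\text{if }h_z=2,\\ \mathbb F_2[x_z,w_z]/(w_z^2)&\text{if }h_z\ge4.\end{cases}$$
The generators $x_z$ and $w_z$ lie in column 1 and have total degrees $z$ and $zh_z-1$. All differentials are generated by $d_{h_z-1}w_z=x_z^{h_z}$.

*Proof.* First let $n=2k+1$. By Bott [Bo], the integral Pontryagin ring of the identity component of $\Omega G$ is torsion-free. It has generators $\sigma_1,\dots,\sigma_{k-1}$ and $2\sigma_k,\dots,2\sigma_{2k-1}$, where $|\sigma_i|=2i$, and relations
$$\sigma_p^2-2\sigma_{p-1}\sigma_{p+1}+\dots\pm2\sigma_{2p}=0\qquad(1\le p<k).$$
Modulo 2, a relation with $2p<k$ reads $\sigma_p^2=0$. A relation with $2p\ge k$ eliminates the generator $2\sigma_{2p}$. The group of components contributes one exterior generator of degree zero.

Thus $H_*(\Omega G)$ has an exterior generator of degree $z-1$ for each $z\le k$. It has polynomial generators of degree $z-1$ for $k<z<n$, and of degree $4i-2$ for $2k<4i\le4k$. The latter numbers $4i$ are exactly the $zh_z$ with $h_z\ge4$. Taking Ext gives the stated $E_2$.

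For even $n$, all three spaces in the fibration $\Omega SO(n-1)\to\Omega G\to\Omega S^{n-1}$ have even homology. Since $H_*(\Omega G)$ is commutative, it is a polynomial ring over $H_*(\Omega SO(n-1))$ on one generator of degree $n-2$. This adds the exterior class $x_{n-1}$ to $E_2$. It comes from $S^{n-1}$ and is therefore a permanent cycle.

For either parity, $E_2$ and $H^*(G)$ have the same dimension in each total degree at most $n-2$. Hence all the $x_z$ are permanent cycles.

Inductively, suppose that a page is a tensor product whose $z$-th factor is $E(z)$ or $\mathbb F_2[x_z]/(x_z^{h_z})$. Its generators lie in column 1 and are therefore primitive. The differential of $w_z$ is primitive of total degree $zh_z$. The only possible nonzero value is $x_z^{h_z}$, and this can occur only for $d_{h_z-1}$. So the next page has the same form. Each of these differentials must occur, since $E_\infty$ is finite-dimensional. ∎

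**Lemma 4.2.** Let $n$ be large and $\ell=\lceil n/L^2\rceil$. There is an integer $J_0=c-O(n\log L)$ such that $H^i(P_{j+\ell})\to H^i(P_j)$ is zero whenever $j\le J_0$ and $i\ge d-nL$.

*Proof.* Put $T=2L^2$. For $z\ge T$ we have $h_z<2n/z\le\ell$, so the $z$-th factor of $E_{\ell+1}$ is $\mathbb F_2[x_z]/(x_z^{h_z})$.

Consider a nonzero monomial of $E_{\ell+1}$ in column $p\le c$ and of total degree at least $d-nL$. Write it as $\mu'\mu''$, where $\mu'$ involves the indices $z<T$ and $\mu''$ involves the others. Then
$$\deg\mu'\le Tp+2nT=O(nL^3).$$
So $\mu''$ is a standard monomial whose complement has degree $O(nL^3)$. That complement has $O(n)$ factors with $z\ge L^3$. It has at most $\sum_{z<L^3}2n/z=O(n\log L)$ other factors. Hence
$$p\ge\operatorname{length}(\mu'')\ge c-O(n\log L).$$
We may therefore choose $J_0=c-O(n\log L)$ so that $E_{\ell+1}$ vanishes in columns $p\le J_0$ and total degrees at least $d-nL$.

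Suppose $\beta\in H^i(P_{j+\ell})$ is nonzero on $P_j$, with $i,j$ as in the statement. Let $p\le j$ be least such that $\beta|_{P_p}\ne0$. Lift $\beta$ to $H^i(P_{j+\ell},P_{p-1})$ and restrict to $H^i(P_p,P_{p-1})$. The resulting element of $E_1$ survives to $E_{\ell+1}$. It is not a boundary, since its image in $H^i(P_p)$ is nonzero. This contradicts the choice of $J_0$. ∎

**Proposition 4.3.** Let $Y,\varphi,s$ be as in Corollary 3.2, and put $J=J_0-s\ell=c-O(n\log L)$. If $V\subset G$ is a union of $J+1$ categorical sets, then the stable class of
$$Y\times V\to S^d,\qquad(p,g)\mapsto\tau(\varphi(p)^{-1}g),$$
has filtration at least $s$.

*Proof.* Up to homotopy, the inclusion $Y\times V\to Y\times G$ factors through
$$Y\times P_J\to Y\times P_{J+\ell}\to\cdots\to Y\times P_{J+s\ell}.$$
Since $\dim Y\le nL$, Lemma 4.2 and the Künneth formula show that each arrow vanishes on cohomology in degrees at least $d$. Apply (2.3). ∎

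## 5. Proof of Theorem A

Keep the notation of Corollary 3.2 and Proposition 4.3. Suppose $\operatorname{cat}G\le2N+J$. Then $G=U\cup V$, where $U$ is a union of $2N$ categorical sets and $V$ is a union of $J+1$. By (2.1), $u|_U=0$.

Let $Z=Y\times G$, and define $\mu:Z\to G$ by $\mu(p,g)=\varphi(p)g$. Put $U'=\mu^{-1}U$ and $V'=\mu^{-1}V$. Let $\tau'$ be the stable cohomotopy class on $Z$ given by $(p,g)\mapsto\tau(g)$. We examine the product $\mu^*u\cdot\tau'\in MU^*(Z)$ in two ways.

First, $\mu^*u$ lifts to the homotopy cofibre $Z/U'$. The homeomorphism $V'\to Y\times V$ given by $(p,g)\mapsto(p,\varphi(p)g)$ and Proposition 4.3 show that $\tau'|_{V'}$ has filtration at least $s$. By excision, $Z/U'\simeq V'/(U'\cap V')$. The diagonal $Z_+\to(Z/U')\wedge Z_+$ therefore factors through $(Z/U')\wedge V'_+$. It follows that $\mu^*u\cdot\tau'$ has filtration at least $s$.

Second, $\tau$ is supported in a ball around the identity. On the product of $Y$ with a slightly larger ball, $\mu$ is homotopic to $\varphi\circ\mathrm{pr}_Y$. Hence
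$$\mu^*u\cdot\tau'=\varphi^*u\times\tau.$$

Composing with a stable section of $\tau$ now shows that $\varphi^*u$ has filtration at least $s$. This contradicts Corollary 3.2. Therefore
$$\operatorname{cat}G>2N+J=nL+c-O(n\log L)=\tfrac32nL-O(n\log L).\qquad∎$$

## 6. Proof of Theorem B

Let $23\le n\le32$, so that $x_1^{32}=0$ in $H^*(G)$. Write $\mathcal P=H^*(SO)$. Let $\mathfrak m$ be its augmentation ideal, and let $\mathfrak k=(x_i:i\ge n)$.

We use the Milnor primitives $Q_0=Sq^1$ and $Q_j=[Sq^{2^j},Q_{j-1}]$ for $j\le3$. They are derivations, and $Q_jx_z=x_{z+2^{j+1}-1}$. All sums over $j$ below run from 0 to 3.

Choose parameters from this table.

| $n$ | $k$ | $g$ | $A=32+2g$ | monomial $\omega$ |
|---|---|---|---|---|
| 23, 24 | 11 | 7 | 46 | $y_1^{11}y_2^{10}y_3^{9}$ |
| 25, 26 | 12 | 10 | 52 | $y_1^{12}y_2^{11}y_3^{10}$ |
| 27–32 | 13 | 12 | 56 | $y_1^{13}y_2^{12}y_3^{10}$ |

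Take $\varphi:Y=(\mathbb RP^{2k})^3\to G$ as in Section 2. Let $t_i\in H^1(Y)$ be the generators, and put
$$y_i=t_i^2,\qquad\sigma=y_1+y_2+y_3=\varphi^*x_1^2,\qquad e=\sum_{i<l}y_i^8y_l^8.$$

**Step 1: secondary classes.** Let $\pi$ be the projection of the sphere bundle of $32\lambda$. Its mod 2 Euler class vanishes, so there is a class $w$ of degree 31 whose coboundary is the Thom class. Each $Q_j$ kills the Thom class of an even multiple of a line bundle. Thus $Q_jw=\pi^*q_j$ for some $q_j\in H^*(G)$.

We claim that there is $b\in H^{31}(Y)$ with
$$\varphi^*q_0=e+Q_0b,\qquad\varphi^*q_j=Q_jb\quad(j=1,2,3).\tag{6.1}$$

The bundle $\varphi^*(32\lambda)$ is pulled back from $16\xi$ on $(\mathbb CP^k)^3$, where $\xi$ is the tensor product of the Hopf bundles. Use $y_i$ also for the generators of the cohomology of $(\mathbb CP^k)^3$. Since $y_i^{16}=0$, the integral Euler class of $16\xi$ is
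$$(y_1+y_2+y_3)^{16}\equiv2e\pmod4.$$
The sphere bundle of $16\xi$ has a unique nonzero mod 2 class $w'$ of degree 31. Half of the Euler class pulls back to an element of order 2, which must be the integral Bockstein of $w'$. So $Q_0w'=e$.

For $i=2,4,8$ we have $Sq^ie=0$. We also have $Sq^iw'=0$, because the coboundary is injective in odd degrees and $w_i(16\xi)=0$. Hence $Q_jw'=0$ for $j=1,2,3$. Over $Y$, the pullbacks of $w$ and $w'$ differ by a class $b$ from the base. This proves (6.1).

**Step 2: dual classes.** We construct $b_j\in H^{d-A-2^{j+1}+2}(G)$ such that
$$\sum_jQ_jb_j=0,\qquad\sum_jx_1^{2g}b_jq_j\ne0.\tag{6.2}$$

Let $\Delta$ be as in (3.4), with $r=3$. It is the sum of the six monomials whose exponents are permutations of $(4,2,1)$. In each row of the table, $\omega$ has coefficient 1 in $\Delta\sigma^ge$:

- In the first row, the three terms of $e$ contribute the coefficients of $(11,2,1)$, $(3,10,1)$ and $(3,2,9)$ in $\Delta\sigma^7=\Delta\,\sigma\,\sigma^2\sigma^4$. Each occurs exactly once, as $(4,2,1)+(7,0,0)$, $(2,4,1)+(1,6,0)$ and $(1,2,4)+(2,0,5)$ respectively.
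- In the other rows, use $\sigma^8e=(y_1y_2y_3)^8$. The exponent $(4,3,2)$ occurs once in $\Delta\sigma^2$, and $(5,4,2)$ occurs once in $\Delta\sigma^4$.

The polynomial $\prod_{S\subset\{1,2,3\}}(X+\sum_{i\in S}y_i)$ is additive. Write it as $\sum_jC_jX^{2^j}$, where $C_0=\Delta$. Since $Q_jt_i=y_i^{2^j}$, the derivation $\sum_jC_jQ_j$ vanishes on $H^*(Y)$.

By Poincaré duality, define $b_j$ by
$$\langle b_jh,[G]\rangle=\text{the coefficient of $\omega$ in }C_j\varphi^*h\qquad(h\in H^*(G)).$$
Then $\sum_j\langle b_jQ_jh,[G]\rangle=0$ for every $h$. Since $Q_j$ vanishes into the top degree, this gives the first part of (6.2). By (6.1), $\langle\sum_jx_1^{2g}b_jq_j,[G]\rangle$ is the coefficient of $\omega$ in $\Delta\sigma^ge$, which is 1.

**Step 3: lengths.** Lift each $b_j$ to $\mathcal P$ as a sum of standard monomials. We claim that, in $\mathcal P$,
$$b_j\in\mathfrak m^{c-A+2},\qquad\sum_jQ_jb_j\in\mathfrak k\,\mathfrak m^{c-A+2}.\tag{6.3}$$

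Let $\psi(i)$ be the greatest length of a standard monomial of degree at most $i$. It is computed by taking the generators of lowest degree first. We have $(h_1,h_3,h_5)=(32,8,8)$ in the first row and $(32,16,8)$ in the other rows.

Every monomial $\beta$ of $b_j$ has length at least $c-\psi(A+14)$. In the three rows, $\psi(A+14)$ is $39$, $42$ and $44$. In each case it is at most $A-3$, which proves the first assertion.

By (6.2), $\sum Q_jb_j$ belongs to the monomial ideal $\mathfrak k$. Each of its monomials therefore lies in $\mathfrak k$. Each has the form $x_i\,\beta/x_{z'}$, with $i$ even and $x_{z'}$ a factor of some $\beta$ as above.

If $i\ge n$, then $x_i\in\mathfrak k$, and $\beta/x_{z'}$ has length at least $c-A+2$, as required.

If $i<n$, let $z$ be the odd part of $i$. Then $h_z\ge4$ and $x_i$ divides $x_z^{h_z/2}$. Our monomial must equal $x_z^{h_z}\gamma$, where $\gamma$ is standard and its exponent of $x_z$ is less than $h_z/2$. The complement of $\gamma$ has degree $A-1+zh_z$ and is divisible by $x_z^{h_z/2}$. Note that $zh_z$ is a multiple of 4 smaller than $2n$. The length of the complement is bounded as follows.

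- In the first row, if $z\ne11$, then $zh_z\le40$ and the length is at most $\psi(85)=44$. If $z=11$, it is at most $2+\psi(67)=43$.
- In the second row, $zh_z\le48$ and the length is at most $\psi(99)=50$.
- In the third row, $zh_z\le60$ and the length is at most $\psi(115)=53$.

Each bound is at most $A-2$. This proves (6.3).

**Step 4: the covering.** Suppose $\operatorname{cat}G\le c$. Write $G=U\cup V$, where $U$ is a union of 32 categorical sets and $V=V_1\cup\dots\cup V_p$ is a union of $p=c-31$ categorical sets. By (2.1), we can pull $w$ back along a section over $U$. This gives $w_U\in H^{31}(U)$ with $Q_jw_U=q_j|_U$.

A null-homotopy of $V_i\to G$ extends the identity of $G$ over the mapping cone of that inclusion. It thus gives a multiplicative lift $s_i:\widetilde H^*(G)\to H^*(G,V_i)$ that commutes with Steenrod operations. In particular,
$$s_i(h)\,h'=s_i(hh')=h\,s_i(h').$$
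Define $\Phi:\mathfrak m^{p+1}\to H^*(G,V)$ on a product of $l\ge p+1$ generators by
$$\Phi(u_1\cdots u_l)=s_1(u_1)\cdots s_p(u_p)\,u_{p+1}\cdots u_l.$$
The preceding identity allows any of the first $p$ factors to be exchanged with any later factor. These exchanges generate all permutations, so $\Phi$ is well defined. The same identity shows that the formula holds for arbitrary $u_i\in\mathfrak m$. Consequently $\Phi$ is $\mathcal P$-linear, commutes with the $Q_j$, and lifts the restriction to $H^*(G)$. It kills $\mathfrak k\,\mathfrak m^{p+1}$, since $\mathcal P$ acts on $H^*(G,V)$ through $H^*(G)$.

We have $2g+c-A+2=p+1$. By (6.3), the classes $a_j=\Phi(x_1^{2g}b_j)$ are defined and satisfy $\sum Q_ja_j=0$. Excision identifies $H^*(G,V)$ with $H^*(U,U\cap V)$, so we may multiply these classes by $w_U$. We obtain
$$\sum_jQ_j(w_Ua_j)=\sum_jq_ja_j\quad\text{in }H^d(G,V).$$
The left side maps to zero in $H^d(G)$, because Steenrod operations into the top degree vanish. The right side maps to a nonzero class by (6.2). This contradiction proves Theorem B. ∎

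## 7. Proof of Theorem D

We use two known results.

**(7.1) The vanishing curve.** There is a function $f(i)=o(i)$ such that, for every connective spectrum $Z$, every element of $\pi_iZ$ of Adams–Novikov filtration at least $f(i)$ is zero. This consequence of the nilpotence theorem [DHS] is due to Hopkins and Smith. In [Ma] it is stated as sublinearity of the $MU$-nilpotence exponent of the Postnikov section $\tau_{\le i}\mathbb S$. The form above follows because $\pi_iZ\cong\pi_i(Z\wedge\tau_{\le i}\mathbb S)$.

**(7.2) The stable Euler class** (see [KW]). The two poles of the fibrewise unreduced suspension of a fibration define its stable cohomotopy Euler class. This class is natural under pullback and multiplicative under fibrewise join. If it vanishes and the fibres are $(q-1)$-connected, with $q\ge2$, then the fibration has a section over the $(2q-1)$-skeleton of the base.

Let $X=Sp(n)$ and $d=\dim X=2n^2+n$. Let $P_j$ be its bar filtration. In this section $MU$ is integral.

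The ring $H_*(\Omega X;\mathbb Z)$ is polynomial on $n$ generators of even degree. So its normalized bar complex $\mathcal B_*$ is exact in homological degrees greater than $n$. For $j\ge n$, the bar spectral sequence gives
$$\widetilde H_*(X/P_j;\mathbb Z)\cong\mathcal B_{j+1}/\partial\mathcal B_{j+2}.$$
This group embeds in $\mathcal B_j$, so it is free abelian. It is concentrated in total degrees congruent to $j+1$ modulo 2. Therefore $MU\wedge X/P_j$ is a free $MU$-module on generators of that parity. By parity, $X/P_j\to X/P_{j+1}$ becomes null after smashing with $MU$. It thus has positive Adams–Novikov filtration.

Put $j=n+f(d)$, so that $j=o(d)$. By (7.1), the stable fundamental class of the framed manifold $X$ maps to zero in $\pi_d^s(X/P_j)$. Under twisted Poincaré duality [KW], this image is the stable Euler class of $P_j\to X$, regarded as a fibration. So that Euler class vanishes.

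Let $\gamma(q)$ be the least number of open sets covering the skeleton $X^{(q)}$, each null-homotopic in $X$. Then $\gamma(q)\le q+1$. For $q\ge2$, replace $X^{(q)}\to X$ by a fibration and take its fibrewise join with $P_j\to X$. The join has $(q-1)$-connected fibres and zero Euler class. By (7.2), it has a section over $X^{(2q-1)}$.

This section covers $X^{(2q-1)}$ by two open sets. The inclusion of one into $X$ lifts up to homotopy to $X^{(q)}$, and that of the other lifts to $P_j$. Hence
$$\gamma(2q-1)\le\gamma(q)+j+1.$$
Start with $q=j+1$ and iterate. For large $n$ this gives
$$\operatorname{cat}X\le(j+1)\bigl(1+\lceil\log_2(d/j)\rceil\bigr).$$
Since $j/d\to0$, the right side is $o(d)=o(n^2)$. ∎

## 8. What remains open

By Theorem B and [IKM], the least $n$ with $\operatorname{cat}SO(n)>c(n)$ lies between 11 and 23. We do not determine it. We also do not determine the order of growth of $\operatorname{cat}SO(n)$, or decide the conjecture $\operatorname{cat}Sp(n)=2n-1$ of [IM].

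## References

[Bo] R. Bott, The space of loops on a Lie group, *Michigan Math. J.* 5 (1958).

[CLOT] O. Cornea, G. Lupton, J. Oprea, D. Tanré, *Lusternik–Schnirelmann Category*, AMS, 2003.

[D1] D. M. Davis, A strong non-immersion theorem for real projective spaces, *Ann. of Math.* 120 (1984).

[D2] D. M. Davis, Bounds for higher topological complexity of real projective space implied by BP, arXiv:1801.06006.

[DHS] E. Devinatz, M. Hopkins, J. Smith, Nilpotence and stable homotopy theory I, *Ann. of Math.* 128 (1988).

[Dr] V. G. Drinfeld, Elliptic modules, *Mat. Sbornik* 94 (1974).

[EKMM] A. Elmendorf, I. Kriz, M. Mandell, J. P. May, *Rings, Modules, and Algebras in Stable Homotopy Theory*, AMS, 1997.

[IK] N. Iwase, A. Kono, Lusternik–Schnirelmann category of Spin(9), arXiv:math/0507491.

[IKM] N. Iwase, K. Kikuchi, T. Miyauchi, On Lusternik–Schnirelmann category of SO(10), *Fund. Math.* 234 (2016), 201–227; arXiv:0712.3637.

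[IM] N. Iwase, M. Mimura, L-S categories of simply-connected compact simple Lie groups of low rank, arXiv:math/0202122.

[IMN] N. Iwase, M. Mimura, T. Nishimoto, Lusternik–Schnirelmann category of non-simply connected compact simple Lie groups, *Topology Appl.* 150 (2005), 111–123.

[JS] I. M. James, W. Singhof, On the category of fibre bundles, Lie groups, and Frobenius maps, *Contemp. Math.* 227 (1999).

[Ko] J. Korbaš, An explicit formula for the cup-length of the rotation group, *Bull. Belg. Math. Soc. Simon Stevin* 24 (2017), 335–338.

[KW] J. R. Klein, E. B. Williams, Homotopical intersection theory I, *Geom. Topol.* 11 (2007).

[Ma] A. Mathew, Examples of descent up to nilpotence, in *Geometric and Topological Aspects of the Representation Theory of Finite Groups*, Springer, 2018.

[MP] E. Macías-Virgós, M. J. Pereira-Sáez, An upper bound for the Lusternik–Schnirelmann category of the symplectic group, arXiv:1202.5570.

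[MT] M. Mimura, H. Toda, *Topology of Lie Groups I, II*, AMS, 1991.

[RS] M. Rothenberg, N. Steenrod, The cohomology of classifying spaces of H-spaces, *Bull. Amer. Math. Soc.* 71 (1965).

[RW] D. Ravenel, W. S. Wilson, The Morava K-theories of Eilenberg–MacLane spaces and the Conner–Floyd conjecture, *Amer. J. Math.* 102 (1980).
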